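\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{co}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{con}[theorem]{Convention}
\numberwithin{equation}{subsection}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Rb}{\overline R}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[The Isomorphism Problem for Group Schemes]{The Isomorphism Problem for Connected Finite Flat Commutative Group Schemes}
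\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a complete discrete valuation ring of characteristic $0$ with perfect residue field of characteristic $p$ and absolute ramification index $e$. We prove that the connected finite flat commutative group schemes over $R$ are all determined by their underlying $R$-schemes if and only if $e<p-1$. By Cartier duality, this settles the isomorphism problem for group algebras of unipotent commutative group schemes. For $e<p-1$ we show more: every morphism of schemes which preserves the origin has a functorial linear part. For arbitrary $e$, the scheme of $p^N$-torsion points of a connected Barsotti-Tate group determines the group scheme of $p^{N-c}$-torsion points once $N\geq 2c$, where $c$ is explicit in terms of $p$, $e$ and the height.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a complete discrete valuation ring $R$ whose fraction field $K$ has characteristic $0$ and whose residue field $k$ is perfect of characteristic $p$. Write $e$ for its absolute ramification index. The \emph{group algebra} $R[G]$ of a finite flat group scheme $G$ over $R$ is the linear dual of $\cO(G)$. If $G$ is commutative, this is the coordinate ring of the Cartier dual, and we call $G$ \emph{unipotent} when that dual is connected.

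The isomorphism problem asks whether the algebra $R[G]$, without its comultiplication, determines $G$. For constant groups it goes back to Higman \cite{Hi}, who treated abelian groups over $\Z$. A finite abelian $p$-group is even determined by its group algebra over $k$, by Deskins \cite{De}. An arbitrary finite $p$-group is determined by its group algebra over $\Z_p$, by Roggenkamp-Scott \cite{RS} and Weiss \cite{We}.

For non-constant group schemes, reduction to $k$ does not help, since $\alpha_p$ and $\mu_p$ have the same coordinate ring. There is also no rigidity forcing morphisms of schemes to be homomorphisms. For instance, let $\mathcal E/R$ be an elliptic curve with supersingular reduction and Weil pairing $\langle\ ,\ \rangle$. Then $(x,y,z)\mapsto(x,y,z\langle x,y\rangle)$ is a non-additive automorphism of the connected scheme $\mathcal E[p]^2\times\mu_p$. After dualizing, the problem for unipotent commutative group schemes reads as follows.

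\medskip
\emph{Let $G$ and $H$ be connected finite flat commutative group schemes over $R$ which are isomorphic as $R$-schemes. Are they isomorphic as group schemes?}
\medskip

Connectedness cannot be dropped, as $\Z/p^2\Z$ and $(\Z/p\Z)^2$ show. The answer is positive for diagonalizable groups by the results above, and groups of order $p$ can be handled with the classification of Tate and Oort \cite{TO}. Raynaud \cite{Ra} proved that for $e<p-1$ the generic fiber \emph{with its group law} determines $G$, but here the group law is exactly what is missing. To our knowledge the general case has not been decided over any $R$. We decide it over every $R$.

\begin{theorem}[Main Theorem]\label{main}
The following are equivalent.
\begin{enumerate}
\item Any two connected finite flat commutative group schemes over $R$ which are isomorphic as $R$-schemes are isomorphic as group schemes.
\item $e<p-1$.
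\end{enumerate}
\end{theorem}

So over $\Z_p$ with $p$ odd, the ring $\cO(G)$ alone determines the Galois module of a connected $G$ and the Dieudonn\'e module of its closed fiber. A group scheme with commutative group algebra is commutative, so Cartier duality gives:

\begin{co}
Suppose $e<p-1$. Let $G$ and $H$ be finite flat group schemes over $R$, with $G$ commutative and unipotent. If $R[G]\simeq R[H]$ as $R$-algebras, then $G\simeq H$.
\end{co}

Call a morphism of $R$-schemes $f:G\to H$ \emph{pointed} if $f(0)=0$. The positive half of the Main Theorem comes from the following statement, which occupies \S2 to \S4.

\begin{theorem}[Linearization Theorem]\label{lin}
Suppose $e<p-1$. To each pointed morphism $f:G\to H$ between connected finite flat commutative group schemes one can attach a homomorphism $L(f):G\to H$ in such a way that $L(g\circ f)=L(g)\circ L(f)$, and $L(f)=f$ whenever $f$ is a homomorphism.
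\end{theorem}

Here is an outline of the proof. In \S2 we factor $f$ as a homomorphism into the multiplicative group $1+A$ of a nilpotent finite flat ring scheme $A$, followed by a homomorphism out of the additive group of $A$. Thus we need an exponential $A\to1+A$. The nilpotence index of $A$ can exceed $p$, so the usual series has no meaning. In \S3 we grade the points of $A$ by their tame inertia weights and prove that multiplication adds these weights \emph{as rational numbers}, and not only modulo $\Z$. Each homogeneous element then has vanishing $(p-1)$-st power and can be exponentiated. The grading is not Galois invariant. However, we show in \S4 that the resulting exponential is the unique solution of a differential equation, and so it is invariant.

In \S5 we construct, for every $R$ with $e\geq p-1$, a connected nilpotent ring scheme whose additive and multiplicative groups are not isomorphic. This completes the proof of the Main Theorem. For truncated Barsotti-Tate groups, only a bounded number of levels can be lost. We prove this in \S6:

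\begin{theorem}\label{bt}
Let $e$ be arbitrary, and let $\cG$ and $\cH$ be connected Barsotti-Tate groups over $R$, with $\cG$ of height $h\geq1$. Put $c=\lfloor\log_p\frac{e(p^h-1)}{p-1}\rfloor$ and let $N\geq\max(2c,1)$. If $\cG[p^N]\simeq\cH[p^N]$ as $R$-schemes, then $\cG[p^{N-c}]\simeq\cH[p^{N-c}]$ as group schemes.
\end{theorem}

The closest results for formal groups are due to Berger \cite{Be}, who proved that two one-dimensional formal group laws with infinitely many common torsion points coincide, and to Serban \cite{Se}. These use torsion points of unbounded order, whereas we are given a single finite scheme. Berger asks in \cite[\S4.1]{Be} whether formal groups with many common torsion points must be close. Theorems \ref{main} and \ref{bt} give a statement of this kind, in any dimension, when the two groups have the same set of $p^N$-torsion points.

Three of our tools have predecessors. Inner Homs and multilinear morphisms of group schemes were studied by Pink and Hedayatzadeh (see \cite{He}). The grading in \S3 is analogous to Wintenberger's splitting of Fontaine-Laffaille modules \cite{Wi}, which concerns $e=1$. The passage to constant terms in \S3.3 is modelled on the Katz-Gabber extension of a local Galois representation to $\mathbb G_m$ \cite{Ka}.

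\begin{con}
From now on, a \emph{group} over $R$ is a finite flat commutative group scheme of $p$-power order. Let $\Rb$ be the integral closure of $R$ in $\overline K$, let $\Gamma_K=\Gal(\overline K/K)$, and put $V(G)=G(\Rb)=G(\overline K)$. Let $W=W(\bar k)$, with Frobenius $\sigma$ and Teichm\"uller map $[\,\cdot\,]$. On $V(G)_W=V(G)\otimes_{\Z_p}W$ we let $\Gamma_K$ act through the first factor and $\sigma$ through the second, so that $V(G)$ is the set of $\sigma$-invariants. We use two results of Raynaud.
\begin{enumerate}
\item[(R1)] If $e<p-1$, the functor $V$ from groups to $\Gamma_K$-modules is fully faithful \cite[Corollaire 3.3.6]{Ra}.
\item[(R2)] For all large $N$, a given group is a closed subgroup of $\cG[p^N]$ for some Barsotti-Tate group $\cG$ \cite[Th\'eor\`eme 3.1.1]{BBM}. By duality, it is also a quotient of a group of this form.
\end{enumerate}
\end{con}

\section{Ring Schemes Attached to a Morphism}

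\subsection{Closures of finite sets of points}
In this section $e$ is arbitrary. If $X$ is finite flat over $R$ with \'etale generic fiber, then $\cO(X)$ embeds in the ring of $\Rb$-valued functions on $X(\Rb)$. So identities between morphisms from $X$ to an affine scheme may be checked on $\Rb$-points.

\begin{lemma}\label{closure}
Let $Y$ be an affine $R$-scheme of finite type with finite generic fiber, and let $S\subset Y(\Rb)$ be $\Gamma_K$-stable. There is a closed subscheme $\overline S\subset Y$, finite flat with \'etale generic fiber, such that $\overline S(\Rb)=S$. If $X$ is finite flat with \'etale generic fiber, every morphism $X\to Y$ sending $X(\Rb)$ into $S$ factors through $\overline S$.
\end{lemma}

\begin{proof}
Define $\cO(\overline S)$ to be the image of $\cO(Y)$ in $\prod_S\Rb$. This ring is torsion free, reduced, finitely generated and integral over $R$. Its generic fiber is the reduced closed subscheme of $Y_K$ whose geometric points are $S$. The last assertion follows from the embedding of $\cO(X)$ mentioned above.
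\end{proof}

In particular, if $Y$ is a group scheme or a ring scheme and $S$ is a subgroup or a subring, then $\overline S$ inherits the operations. For groups $G$ and $H$, the functor $\Mor(G,H)$ of morphisms of schemes is a Weil restriction along $G\to\operatorname{Spec}R$. It is thus an affine group scheme of finite type with finite generic fiber. The ring scheme $\End(H)$ of group endomorphisms is closed in $\Mor(H,H)$. So Lemma \ref{closure} applies to both.

\subsection{Factorization of a pointed morphism}

\begin{definition}
A \emph{nilpotent ring scheme} is a group $A$ with a bilinear, commutative and associative multiplication $A\times A\to A$ such that the ring $V(A)$ is nilpotent. We write $1+A$ for the scheme $A$ with the group law $(a,b)\mapsto a+b+ab$, and denote its points by $1+a$.
\end{definition}

\begin{prop}\label{factor}
Let $f:G\to H$ be a pointed morphism between groups, with $G$ connected. There exist a connected nilpotent ring scheme $A$ and homomorphisms $\rho:G\to1+A$ and $\lambda:A\to H$ such that $f(x)=\lambda(\rho(x)-1)$.
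\end{prop}

\begin{proof}
Let $\Phi$ be the closure of $\Mor(G,H)(\Rb)$ in $\Mor(G,H)$. It is a group, and $f\in\Phi(R)$. By Lemma \ref{closure}, the translation action $(x\cdot g)(y)=g(x+y)$ restricts to an action of $G$ on $\Phi$. This gives a multiplicative morphism $\rho:G\to\End(\Phi)$.

Let $S\subset\End(\Phi)(\Rb)$ be the additive group generated by the $\rho(x)-1$ with $x\in V(G)$. It is $\Gamma_K$-stable, and for large $N$ it is the image of the augmentation ideal of $(\Z/p^N)[V(G)]$. Hence it is a commutative nilpotent subring. Put $A=\overline S$. The morphism $\rho-1$ factors through $A$, and then through the identity component $A^0$ because $G$ is connected. Its values generate $S$, so $A=A^0$. Finally, put $\lambda(a)=(af)(0)$. Then $\lambda(\rho(x)-1)=f(x)-f(0)=f(x)$.
\end{proof}

\section{The Grading Theorem}

Let $\Xi=\Z_{(p)}\cap[0,1)$. For $r\in\Xi$ and $j\geq0$, let $r^{(j)}\in\Xi$ be the fractional part of $p^jr$. The map $r\mapsto r^{(1)}$ is a permutation of $\Xi$ with finite orbits. The aim of this section is the following result.

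\begin{theorem}[Grading Theorem]\label{grading}
Suppose $e<p-1$. There are decompositions of $W$-modules $V(G)_W=\bigoplus_{r\in\Xi}V(G)_r$, functorial in the group $G$, with the following properties.
\begin{enumerate}
\item $V(G)_r=0$ for $r>e/(p-1)$. If $G$ is connected, then $V(G)_0=0$.
\item $\sigma(V(G)_r)=V(G)_{r^{(1)}}$.
\item Every bilinear morphism $G_1\times G_2\to H$ sends $V(G_1)_r\times V(G_2)_s$ into $V(H)_{r+s}$, which is understood to be $0$ when $r+s\geq1$.
\end{enumerate}
\end{theorem}

Parts (1) and (2) are essentially Raynaud's description of tame inertia in \cite[\S3.4]{Ra}. The new point is the vanishing in (3).

\subsection{Kisin modules and homomorphisms over $\Rb$}
In this subsection $e$ is arbitrary. Let $C$ be the completion of $\overline K$ and $C^\flat$ its tilt. A compatible system of $p$-power roots of a uniformizer of $R$ defines an element $t\in\cO_{C^\flat}$. Its stabilizer $\Gamma_\infty\subset\Gamma_K$ is the absolute Galois group of $k((t))$, and $C^\flat$ is a completed algebraic closure of $k((t))$. Embed $\fS=W(k)[[u]]$ in $W(\cO_{C^\flat})$ by $u\mapsto[t]$, so that the Frobenius satisfies $\varphi(u)=u^p$. Let $E(u)$ be the Eisenstein polynomial of the uniformizer.

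By a \emph{Kisin module} we mean a finite $\fS$-module $\fM$, killed by a power of $p$ and without $u$-torsion, with a semilinear map $\varphi$ such that $E\fM\subset\fS\cdot\varphi(\fM)$. Write $V^\vee=\Hom(V,\Q_p/\Z_p)$.

\begin{theorem}[Kisin; Kim, Lau, Liu; Bhatt-Morrow-Scholze]\label{kisin}
\
\begin{enumerate}
\item There is an exact anti-equivalence $G\mapsto\fM(G)$ from groups to Kisin modules, with a natural isomorphism
$$\fM(G)\otimes_\fS W(C^\flat)\simeq V(G)^\vee\otimes_{\Z_p}W(C^\flat)$$
which respects $\varphi$ and $\Gamma_\infty$. If $\cG$ is a Barsotti-Tate group, then $\fM(\cG[p^N])$ is free over $\fS/p^N$, with reduction $\fM(\cG[p])$ modulo $p$.
\item The submodule $\Lambda(G)=\fM(G)\otimes_\fS W(\cO_{C^\flat})$ of $V(G)^\vee\otimes W(C^\flat)$ does not depend on $t$, and is unchanged when $K$ is replaced by a finite extension.
\end{enumerate}
\end{theorem}

\begin{proof}
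For (1), see \cite[Theorems 2.2.7 and 2.3.5]{Ki} when $p>2$, and \cite{Kim, La1, La2, Li} when $p=2$. For (2), let $T$ be the dual of the Tate module of $\cG$. By \cite[Theorem 4.28 and Proposition 4.34]{BMS}, the Frobenius twist of the corresponding submodule of $T\otimes W(C^\flat)$ is determined by $T$ and the de Rham lattice in $T\otimes B_{\rm dR}$. These data are insensitive to $t$ and to finite extensions. This gives (2) for $\cG[p^N]$. If $G\subset\cG[p^N]$ as in (R2), then $\Lambda(G)$ is the image of $\Lambda(\cG[p^N])$.
\end{proof}

A Kisin module is a successive extension of free $k[[u]]$-modules. This is why $\Lambda(G)$ is a submodule, and it also shows that $\Lambda$ is exact.

\begin{lemma}\label{stable}
Every $\Gamma_\infty$-stable subgroup $V'\subset V(G)$ is $\Gamma_K$-stable.
\end{lemma}

\begin{proof}
Under Fontaine's equivalence between $\Gamma_\infty$-modules and \'etale $\varphi$-modules \cite{Fo}, $V'$ corresponds to a quotient of $\fM(G)[1/u]$. The image of $\fM(G)$ in this quotient is a Kisin module. It gives a homomorphism $G'\to G$ which maps $V(G')$ onto $V'$.
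\end{proof}

The next lemma is a form of Dieudonn\'e theory over $\cO_C$. We deduce it from Theorem \ref{kisin}.

\begin{lemma}\label{criterion}
An additive map $h:V(G)\to V(H)$ is induced by a homomorphism $G_{\Rb}\to H_{\Rb}$ if and only if its transpose $h^*$ sends $\Lambda(H)$ into $\Lambda(G)$.
\end{lemma}

\begin{proof}
By Theorem \ref{kisin} (2), we may enlarge $K$ until all points of $G$ and $H$ are rational. Let $Y\subset G\times H$ be the closure of the graph of $h$, and put $X=(G\times H)/Y$. The map $h$ extends over $\Rb$ exactly when $Y\to G$ is an isomorphism. As $Y$ and $G$ have the same order, this means $Y\cap H=0$, or equivalently that $H\to X$ is a closed immersion.

Let $H'\subset X$ be the closure of the image of $V(H)$. Then $\fM(X)\to\fM(H')$ is surjective and $\fM(H')\to\fM(H)$ is injective. So $H\to H'$ is an isomorphism if and only if $\fM(X)\to\fM(H)$ is surjective. By Nakayama's lemma, this is equivalent to the surjectivity of $\Lambda(X)\to\Lambda(H)$. We conclude because exactness gives
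$$\Lambda(X)=\{(\alpha,\beta)\in\Lambda(G)\oplus\Lambda(H):\alpha+h^*\beta=0\}.\qedhere$$
\end{proof}

\subsection{A normal form for Frobenius}
For the rest of \S3 we suppose $e<p-1$. Theorem \ref{grading} over the completed strict henselization of $R$ implies the theorem over $R$. So we also suppose $k=\bar k$.

Let $\cG$ be a Barsotti-Tate group and $\fM=\fM(\cG[p^N])$. Filter $\cG[p]$ by flat closed subgroups so that each quotient $G_0$ has simple Galois module $V(G_0)$. The action on $V(G_0)$ factors through the abelian tame quotient of $\Gamma_K$. So $V(G_0)$ is a line over its endomorphism field $\F$, and $\F$ acts on $G_0$ by (R1). The embeddings $\F\to k$ split $\fM(G_0)$ into free $k[[u]]$-modules of rank one, which $\varphi$ permutes cyclically. The map $\beta\mapsto\varphi^n(\beta)/\beta$ is surjective on $k[[u]]^\times$ for $n\geq1$. We can therefore choose generators such that $\varphi$ sends each one to $u^a$ times the next, where $0\leq a\leq e$.

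Lifting these generators, we obtain a basis $(x_i)_{i\in I}$ of $\fM$, a permutation $\tau$ of $I$, a $\tau$-invariant function $n:I\to\Z$ and integers $0\leq a_i\leq e$ such that
$$\varphi(x_i)\equiv u^{a_i}x_{\tau i}\quad\text{modulo $p$ and the $x_j$ with $n(j)<n(i)$}.$$
Put $r_i=\sum_{l\geq0}a_{\tau^li}\,p^{-l-1}$, the sum being taken in $\mathbb R$. The expansion is periodic, so
\begin{equation}\label{weights}
r_i\in\Xi,\qquad r_i\leq e/(p-1),\qquad pr_i=a_i+r_{\tau i}.
\end{equation}

Let $\varphi_0$ be the semilinear map on $\fM[1/u]$ with $\varphi_0(x_i)=u^{a_i}x_{\tau i}$. Let $E_{ji}$ be the elementary matrix sending $x_i$ to $x_j$. Denote by $\fn$ the $W_N(k)((u))$-span of all the $pE_{ji}$ and of the $E_{ji}$ with $n(j)<n(i)$. This is a nilpotent ring, and $\varphi=U\varphi_0$ with $U\in1+\fn$. We give $u^aE_{ji}$ the \emph{weight} $a+r_j-r_i$, and write $X^+$ for the sum of the terms of positive weight in a matrix $X$.

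\begin{lemma}\label{normal}
The basis $(x_i)$ of $\fM$ can be chosen so that $U\in1+\fn$ and $U^+=0$.
\end{lemma}

\begin{proof}
Define a ring endomorphism $\Ps$\ignorespaces
\unskip\ of the matrix ring by $\varphi_0X=\Psi(X)\varphi_0$. Explicitly,
$$\Psi(cu^aE_{ji})=\sigma(c)\,u^{pa+a_j-a_i}E_{\tau j,\tau i}.$$
So $\Psi$ preserves each $\fn^m$, and it multiplies weights by $p$ in view of \eqref{weights}. Each $\fn^m$ is spanned by matrices $p^lE_{ji}$, and so is also preserved by $X\mapsto X^+$.

Suppose $U^+\in\fn^m$, which holds initially with $m=1$. The series $X=\sum_{l\geq0}\Psi^l(U^+)$ converges $u$-adically in $\fn^m$, and $X-\Psi(X)=U^+$. Since $|r_j-r_i|<1$, a term of positive weight has $a\geq0$. Hence $1+X$ is an automorphism of $\fM$. Using it to change the basis replaces $U$ by
$$U'=(1+X)^{-1}U(1+\Psi(X))\equiv U-U^+\pmod{\fn^{m+1}}.$$
Thus $U'\in1+\fn$ and $U'^+\in\fn^{m+1}$. The process ends because $\fn$ is nilpotent.
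\end{proof}

\subsection{Proof of Theorem \ref{grading}}
The Hahn series field $\fF=k((t^\Q))$ is complete and algebraically closed. Fix an isometric embedding $C^\flat\subset\fF$ over $k((t))$. Let $\fF_-$ be the subring of series with all exponents $\leq0$, and $\fF_+$ the set of series with all exponents $>0$. The constant term is a ring homomorphism $\fF_-\to k$.

The group $\Delta=\Hom(\Q/\Z,k^\times)$ acts on $\fF$ by $\delta(\sum c_qt^q)=\sum\delta(q)c_qt^q$. It fixes $k((t))$, so we get a homomorphism $\Delta\to\Gamma_\infty$. Its image maps onto the tame quotient of $\Gamma_\infty$, and hence onto that of $\Gamma_K$. For a group $G$ and $r\in\Xi$, define
$$V(G)_r=\{v\in V(G)_W:\ \delta v=[\delta(r)]v\text{ for all }\delta\in\Delta\}.$$
The characters $\delta\mapsto\delta(r)\in k^\times$, for $r\in\Xi$, are pairwise distinct. Functoriality and property (2) are immediate.

Take first $G=\cG[p^N]$, write $V=V(G)$, and identify $V^\vee$ with $\Hom(V,\Z/p^N)$. Choose a basis as in Lemma \ref{normal}. The elements $z_i=[t^{-r_i}]x_i$ form a basis of $V^\vee\otimes W_N(\fF)$.

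\begin{lemma}\label{span}
The $z_i$ form a $W_N(\fF_-)$-basis of $V^\vee\otimes W_N(\fF_-)$.
\end{lemma}

\begin{proof}
Let $Z$ be their $W_N(\fF_-)$-span. We have $\varphi_0(z_i)=z_{\tau i}$. Since $U^+=0$, the matrices of $U$ and $U^{-1}$ in the basis $(z_i)$ have entries in $W_N(\fF_-)$. So $Z$ is $\varphi$-stable.

Filter $(V^\vee\otimes W_N(\fF))/Z$ by the powers of $p$, and refine this filtration using $n$. On each graded piece, $\varphi$ permutes copies of $\fF/\fF_-\simeq\fF_+$ and acts on them by $p$-th powers. This multiplies valuations by $p$, so there is no nonzero fixed vector. Hence $V^\vee\subset Z$. The same argument applies to the dual $\varphi$-module, where $U$ is replaced by its inverse transpose, and shows that $V$ lies in the dual of $Z$. These two inclusions give $Z=V^\vee\otimes W_N(\fF_-)$.
\end{proof}

Taking constant terms, we get a basis $(\bar z_i)$ of $V^\vee\otimes W$. Let $(v_i)$ be the dual basis of $V_W$. The $x_i$ are fixed by $\Delta$, so $\delta\bar z_i=[\delta(r_i)]^{-1}\bar z_i$ and $v_i\in V_{r_i}$. Therefore $V_W=\bigoplus V_r$, and $V_r$ is spanned by the $v_i$ with $r_i=r$. By (R2) and \eqref{weights}, the decomposition and the first half of (1) hold for all groups. In particular, each functor $G\mapsto V(G)_r$ is exact.

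If $V(G)_0\neq0$, then $G$ has a subquotient $G_0$ such that $V(G_0)$ is simple and has nonzero $\Delta$-invariants. The action of $\Gamma_K$ on $V(G_0)$ is tame, so it must be trivial. By (R1), $G_0$ is \'etale, and $G$ is not connected. This proves (1).

\begin{lemma}\label{filtered}
A homomorphism $h:G_{\Rb}\to H_{\Rb}$ sends $V(G)_r$ into $\bigoplus_{s\geq r}V(H)_s$.
\end{lemma}

\begin{proof}
By (R2) and exactness, we may assume that $G=\cG[p^N]$ and $H=\cH[p^N]$. Let $x'_j$, $r'_j$ and $z'_j$ be the above data for $H$. By Lemma \ref{criterion}, $h^*x'_j=\sum_ic_{ij}x_i$ with $c_{ij}\in W_N(\cO_{C^\flat})$. Then
$$h^*z'_j=\sum_ic_{ij}[t^{r_i-r'_j}]\,z_i.$$
As $h^*$ is defined over $\Z/p^N$, Lemma \ref{span} shows that all these coefficients lie in $W_N(\fF_-)$. When $r_i>r'_j$, the Witt components of the coefficient also lie in $\fF_+$, so it vanishes. Taking constant terms, we find that $\bar z'_j$ kills $h(v_i)$ whenever $r'_j<r_i$.
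\end{proof}

It remains to prove (3). Let $m:G_1\times G_2\to H$ be bilinear, $x\in V(G_1)_r$ and $y\in V(G_2)_s$. Since $m$ commutes with $\Delta$, the element $m(x,y)$ is homogeneous, and its weight is the fractional part of $r+s$. For each $x'\in V(G_1)$, the map $m(x',\cdot)$ is a homomorphism over $\Rb$. By Lemma \ref{filtered} and $W$-linearity, $m(x,y)$ has no component of weight less than $s$. If $r+s\geq1$, the fractional part is $r+s-1<s$, and so $m(x,y)=0$. \qed

\section{Proof of the Linearization Theorem}

Throughout this section $e<p-1$.

\subsection{The exponential of a nilpotent ring scheme}

\begin{definition}
A tuple $(r_1,\dots,r_n;s)$ of nonzero elements of $\Xi$, with $n\geq1$, is \emph{admissible} if
$$r_1^{(j)}+\dots+r_n^{(j)}=s^{(j)}\leq e/(p-1)\quad\text{for all }j\geq0.$$
\end{definition}

\begin{lemma}\label{digits}
Let $r\in\Xi$ be nonzero. Then $r^{(j)}\in\Z_{(p)}^\times$ for some $j$, and $r$ occurs at most $p-2$ times among the $r_i$ of an admissible tuple.
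\end{lemma}

\begin{proof}
Choose $j$ with $r^{(j)}\geq1/p$. Then $r^{(j+1)}=pr^{(j)}-a$ for an integer $1\leq a\leq p-1$, so $r^{(j+1)}$ is a unit. The second assertion follows from
$$(p-1)r^{(j)}\geq\frac{p-1}{p}>\frac{p-2}{p-1}\geq\frac e{p-1}.\qedhere$$
\end{proof}

Let $A$ be a connected nilpotent ring scheme. By Theorem \ref{grading}, $B=V(A)_W=\bigoplus_{r>0}B_r$ is a graded $W$-algebra without unit. Applying the ring automorphisms $\sigma^j$, we see that
\begin{equation}\label{adm}
B_{r_1}\cdots B_{r_n}\neq0\ \Longrightarrow\ (r_1,\dots,r_n;\textstyle\sum r_i)\text{ is admissible}.
\end{equation}
In particular, every product of $p-1$ elements of one $B_r$ is zero. For $x=\sum x_r\in B$, define
\begin{equation}\label{expdef}
\exp(x)=\prod_r\ \sum_{i=0}^{p-2}\frac{x_r^i}{i!}\ \in\ 1+B.
\end{equation}

\begin{prop}\label{exp}
The map $\exp$ is an injective homomorphism $B\to1+B$. Its restriction to $V(A)$ is induced by an isomorphism of group schemes $A\to1+A$.
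\end{prop}

\begin{proof}
It is a homomorphism because $B_r^{p-1}=0$. It is injective because $x$ and $\exp(x)-1$ have the same component of least weight. It commutes with $\sigma$, so it maps the finite set $V(A)$ bijectively onto $1+V(A)$. By (R1), we only have to show that it commutes with $\Gamma_K$.

Let $D$ be a $W$-linear derivation of $B$, extended by zero on $W$. For $x\in B_r$ we have $x^{p-1}=0$, so
$$D(\exp x)=D\Bigl(\sum_{i=0}^{p-1}\frac{x^i}{i!}\Bigr)=D(x)\exp(x).$$
By multiplicativity, for every $x\in B$ the element $g=\exp(x)$ satisfies
\begin{equation}\label{ode}
D(g)=D(x)\,g\quad\text{for all $W$-linear derivations $D$ of $B$}.
\end{equation}
We claim that \eqref{ode} has no other solution in $1+B$. The quotient of two solutions has the form $1+y$, where $y\in B$ is killed by all derivations. Let $D_j$ act on each $B_r$ by the scalar $r^{(j)}$. It is a derivation by \eqref{adm}, and the $D_j$ have no common kernel by Lemma \ref{digits}. So $y=0$, as claimed.

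The group $\Gamma_K$ acts on $B$ by $W$-algebra automorphisms, and so it permutes the derivations. The claim now gives $\gamma(\exp x)=\exp(\gamma x)$ for all $\gamma\in\Gamma_K$.
\end{proof}

\subsection{Graded polynomial maps}
Let $G$ and $H$ be connected groups.

\begin{definition}
A \emph{term of degree $n$} is a map $V(G)_W\to V(H)_W$ of the form $x\mapsto b(x_{r_1},\dots,x_{r_n})$, where $(r_1,\dots,r_n;s)$ is admissible and $b:\prod_iV(G)_{r_i}\to V(H)_s$ is $W$-multilinear. A \emph{graded polynomial} is a finite sum of terms. Its \emph{linear part} is the sum of its terms of degree $1$.
\end{definition}

If we substitute one graded polynomial into another and expand by multilinearity, we get a graded polynomial. Its linear part is the composite of the two linear parts. An arbitrary polynomial is not determined by its values on a finite group, but for graded polynomials we have:

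\begin{lemma}\label{unique}
If a graded polynomial $F$ vanishes on $V(G)$, then its linear part is zero.
\end{lemma}

\begin{proof}
Consider the orbits $O$ of $r\mapsto r^{(1)}$ on the set of weights of $G$. Choose $r_O\in O$ for each, and put $T=\prod_O\F_{p^{|O|}}^\times$. Let $c=(c_O)\in T$ act on the summand of weight $r_O^{(j)}$ by $[c_O]^{p^j}$. This action commutes with $\sigma$, so it preserves $V(G)$.

Write $F=\sum_\alpha F_\alpha$, where $F_\alpha$ collects the terms in which each weight $r$ occurs $\alpha(r)$ times. Then $F_\alpha(cx)=\chi_\alpha(c)F_\alpha(x)$, where
$$\chi_\alpha(c)=\prod_O[c_O]^{m_O},\qquad m_O=\sum_{0\leq j<|O|}\alpha(r_O^{(j)})\,p^j.$$
By Lemma \ref{digits}, $\alpha(r)\leq p-2$. So $m_O<p^{|O|}-1$, and the characters $\chi_\alpha$ are pairwise distinct. The order of $T$ is prime to $p$, so averaging over $T$ shows that each $F_\alpha$ vanishes on $V(G)$. Those of degree $1$ are $W$-linear, and hence zero.
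\end{proof}

\begin{proof}[Proof of Theorem \ref{lin}]
Given $f$, choose $A$, $\rho$ and $\lambda$ as in Proposition \ref{factor}. By Proposition \ref{exp}, $\rho=\exp\circ\,\ell$ for a homomorphism $\ell:G\to A$. Put $L(f)=\lambda\circ\ell$.

Both $\ell$ and $\lambda$ respect the gradings. By \eqref{adm} and \eqref{expdef},
$$F(x)=\lambda\bigl(\exp(\ell(x))-1\bigr)$$
is a graded polynomial with linear part $L(f)$, and it agrees with $f$ on $V(G)$. By Lemma \ref{unique}, every graded polynomial which agrees with $f$ on $V(G)$ has this linear part. So $L(f)$ does not depend on our choices, and substitution gives $L(g\circ f)=L(g)\circ L(f)$. If $f$ is a homomorphism, its $W$-linear extension is a sum of terms of degree $1$, so $L(f)=f$.
\end{proof}

\section{Proof of the Main Theorem}

\subsection{The case $e<p-1$}
Let $f:G\to H$ be an isomorphism of $R$-schemes between connected groups. After translating by $-f(0)\in H(R)$, we may assume that $f$ is pointed. By Theorem \ref{lin}, $L(f)$ and $L(f^{-1})$ are mutually inverse homomorphisms.

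\subsection{The case $e\geq p-1$}
The groups $A$ and $1+A$ have the same underlying scheme. So it suffices to prove the following.

\begin{prop}\label{counter}
If $e\geq p-1$, there is a connected nilpotent ring scheme $A$ over $R$ such that the Galois modules $V(A)$ and $V(1+A)$ are not isomorphic.
\end{prop}

We first construct $A$. For $i\in\{0,1\}$ put $Q_i=k[[u]][x_i,y_i]/(x_i^p)$. Let $\varphi$ be the semilinear ring endomorphism of $Q_0\times Q_1$ which exchanges the two factors and satisfies
$$\varphi(x_0)=ux_1,\qquad\varphi(x_1)=x_0,\qquad\varphi(y_0)=y_1,\qquad\varphi(y_1)=uy_0+x_0.$$
Let $\fM$ be the $k[[u]]$-span of $x_0,x_1,y_0,y_1$. Let $\fP$ be the span of the monomials $x_i^ay_i^b\in Q_i$ with $0\leq a\leq p-1$ and $b\in\{0,1\}$. Both are $\varphi$-stable. The span of $\varphi(\fP)$ contains $u^ax_1^ay_1^b$, $x_0^a$ and $ux_0^ay_0$, so it contains $u^{p-1}\fP$. Since $e\geq p-1$, Theorem \ref{kisin} gives a group $\Phi$ with $\fM(\Phi)=\fP$.

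Let $S_1$ be the group of $k[[u]]$-linear maps $v:\fM\to C^\flat$ which commute with $\varphi$. Such a map is determined by $X=v(x_1)$ and $Y=v(y_0)$, which are subject to
\begin{equation}\label{XY}
X^{p^2}=tX,\qquad Y^{p^2}=tY+X^p.
\end{equation}
In particular, $v$ takes values in $\cO_{C^\flat}$. Let $c\in\F=\F_{p^2}$ act on $Q_i\otimes C^\flat$, and on the values $v(x_i)$ and $v(y_i)$, by $c^{p^i}$. Then $S_1$ is a plane over $\F$. Choose a basis $\xi,\eta$ such that $X=0$ at $\xi$.

The inertia subgroup $J$ of $\Gamma_\infty$ acts $\F$-linearly on $S_1$. By \eqref{XY}, it acts on $\F\xi$ through a character $\theta$ of order $p^2-1$, and on $S_1/\F\xi$ through $\theta^p$. Normalize the valuation so that $t$ has valuation $1$. When $X\neq0$, the valuation of $Y$ is $1/(p(p^2-1))$, so wild inertia acts nontrivially. Hence there is $\gamma\in J$ with
\begin{equation}\label{gamma}
\gamma\xi=\xi,\qquad\gamma\eta=\eta+c\xi,\qquad c\in\F^\times.
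\end{equation}

For $v\in S_1$, let $\partial_v$ be the derivation $v(x_i)\,\partial/\partial x_i+v(y_i)\,\partial/\partial y_i$ on each $Q_i\otimes C^\flat$. It commutes with $\varphi$, as one checks on the generators, and it preserves $\Lambda(\Phi)=\fP\otimes\cO_{C^\flat}$. By Lemma \ref{criterion}, it is the transpose of an endomorphism of $\Phi_{\Rb}$. This embeds $S_1$ in $\End(\Phi)(\Rb)$, compatibly with $\Gamma_\infty$.

Let $S$ be the subring without unit generated by $S_1$. The $\partial_v$ commute and depend $\F$-linearly on $v$. On $\fP\otimes C^\flat$ we have $\partial_\xi^2=\partial_\eta^p=0$ and $\partial_\eta^{p-1}\partial_\xi\neq0$. The socle of $\F[\eta,\xi]/(\eta^p,\xi^2)$ is spanned by $\eta^{p-1}\xi$, so $S$ is identified with the maximal ideal of this ring. The decomposition by degree
$$S=S_1\oplus\dots\oplus S_p,\qquad S_p=\F\eta^{p-1}\xi,$$
is $J$-stable. By Lemma \ref{stable}, applied to the closure of $\End(\Phi)(\Rb)$, the ring $S$ is $\Gamma_K$-stable. So $A=\overline S$ is a nilpotent ring scheme.

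\begin{proof}[Proof of Proposition \ref{counter}]
The module $S_1$ has no nonzero quotient on which $J$ acts trivially, so $S_1\subset V(A^0)$. Multiplication maps the connected scheme $A^0\times A^0$ into $A^0$, and $S_1$ generates $S$. Hence $A$ is connected.

Put $\epsilon(a)=\sum_{i=0}^{p-1}a^i/i!$. Products of $p$ elements vanish in $S/S_p$, so $\epsilon$ induces an isomorphism $S/S_p\simeq(1+S)/(1+S_p)$. We obtain an exact sequence of $J$-modules
$$0\to S_p\to1+S\to S/S_p\to0.$$
Suppose that $1+S\simeq S=S_p\oplus S/S_p$. Applying $\Hom_J(S/S_p,\cdot)$ and counting, we see that the sequence splits. Restricting a splitting to $S_1$ gives a homomorphism $s(v)=\epsilon(v)+g(v)$, where $g:S_1\to S_p$ is a $J$-equivariant map of sets.

On $\F\xi$ the map $\epsilon(v)=1+v$ is a homomorphism, so $g$ is additive there. The character of $S_p$ is $\theta^{p(p-1)+1}=\theta^{2-p}$. It differs from $\theta$ and from $\theta^p$, because $p^2-1$ does not divide $2p-2$. So $g$ vanishes on $\F\xi$. Comparing components of degree $p$ in $s(\eta+c\xi)=s(\eta)s(c\xi)$ now gives
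$$g(\eta+c\xi)=g(\eta)+\frac{c\,\eta^{p-1}\xi}{(p-1)!}.$$
On the other hand, the element $\gamma$ of \eqref{gamma} acts trivially on $S_p$, so $g(\eta+c\xi)=\gamma g(\eta)=g(\eta)$. This is a contradiction.
\end{proof}

This finishes the proof of Theorem \ref{main}.

\section{Application to Barsotti-Tate Groups}

\subsection{Proof of Theorem \ref{bt}}
Here $e$ is arbitrary. Put $G=\cG[p^N]$ and $H=\cH[p^N]$, and let $f:G\to H$ be an isomorphism of schemes, which we may take to be pointed. Extend $f$ linearly to $\tilde f:\Z_p[V(G)]\to V(H)$, and write $\langle x\rangle$ for the element of the group ring given by $x\in V(G)$. Let $d\geq1$ be the largest integer such that $\tilde f$ is nonzero on the $d$-th power of the augmentation ideal.

\begin{lemma}\label{degree}
We have $d\leq e(p^h-1)/(p-1)$.
\end{lemma}

\begin{proof}
The formula $m(x_1,\dots,x_d)=\tilde f(\prod_i(\langle x_i\rangle-1))$ defines a nonzero multilinear morphism $G^d\to H$. Filter $G$ by flat closed subgroups whose successive quotients have simple Galois modules. Restrict $m$ to a minimal product of steps of this filtration on which it is nonzero. It then descends to a nonzero multilinear morphism $m':G_1\times\dots\times G_d\to H$, where each $G_i$ is connected, killed by $p$, and of order at most $p^h$.

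For a nonzero point $x$ of a connected group, let $v(x)>0$ be the least valuation at $x$ of a function vanishing at the origin, normalized by $v(p)=e$. A nonzero point $x_i$ of $G_i$ has at most $p^h-1$ conjugates, so $v(x_i)\geq1/(p^h-1)$. Choose the $x_i$ so that $z=m'(x_1,\dots,x_d)\neq0$. Pullback by $m'$ sends the augmentation ideal of $\cO(H)$ into the tensor product of those of the $\cO(G_i)$. Hence $v(z)\geq d/(p^h-1)$.

On the formal group of $\cH$, multiplication by $p$ has linear part $p$, and its terms of degree less than $p$ are divisible by $p$. Since $pz=0$, it follows that $p\,v(z)\leq e+v(z)$. The two estimates give the lemma.
\end{proof}

By Lemma \ref{degree}, $p^c/n\in\Z_p$ for $1\leq n\leq d$. Define morphisms $G\to H$ by
$$f_n(x)=\tilde f((\langle x\rangle-1)^n)=\sum_j(-1)^{n-j}\binom njf(jx),\qquad w=\sum_{n=1}^d(-1)^{n-1}\frac{p^c}{n}f_n.$$
The functional equation of the logarithm, truncated in degree $d$ and multiplied by $p^c$, shows that $w$ is a homomorphism. Let $f^*:\omega_H\to\omega_G$ be the map induced by $f$ on cotangent modules at the origin. For $n\geq2$ we have $\sum_j(-1)^j\binom njj=0$, so $f_n^*=0$. Thus $w^*=p^cf^*$.

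For $n\leq d$, the assumption $N\geq2c$ gives
$$\binom{p^N}{n}=(-1)^{n-1}\frac{p^N}{n}\prod_{j=1}^{n-1}\Bigl(1-\frac{p^N}{j}\Bigr)\equiv(-1)^{n-1}\frac{p^N}{n}\pmod{p^N}.$$
Therefore
$$p^{N-c}w(x)=\sum_{n=1}^d\binom{p^N}{n}f_n(x)=f(p^Nx)=0.$$
So $w$ takes values in $\cH[p^{N-c}]$ and kills $p^{N-c}G=\cG[p^c]$. It is thus the composite of $p^c:G\to\cG[p^{N-c}]$ with a homomorphism $w':\cG[p^{N-c}]\to\cH[p^{N-c}]$.

On cotangent modules, the first of these maps induces the injection $p^c:\omega_\cG/p^{N-c}\to\omega_\cG/p^N$. Hence $w'^*$ is the reduction of $f^*$ modulo $p^{N-c}$, which is an isomorphism. As its source is connected, $w'$ is a closed immersion. Finally, $G$ and $H$ have the same order, so $\cG$ and $\cH$ have the same height, and $w'$ is an isomorphism. \qed

\begin{co}
Let $\mathcal A$ and $\mathcal B$ be abelian schemes over $R$.
\begin{enumerate}
\item If $e<p-1$ and $\mathcal A[p^N]\simeq\mathcal B[p^N]$ as $R$-schemes, then $\mathcal A[p^N]^0\simeq\mathcal B[p^N]^0$ as group schemes.
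\item For any $e$, if $\mathcal A[p^N]\simeq\mathcal B[p^N]$ as $R$-schemes for infinitely many $N$, then $\mathcal A$ and $\mathcal B$ have isomorphic formal groups.
\end{enumerate}
\end{co}

\begin{proof}
After a translation, an isomorphism of schemes matches the identity components. So (1) follows from Theorem \ref{main}. In (2), Theorem \ref{bt} shows that the finite set of group isomorphisms $\mathcal A[p^n]^0\to\mathcal B[p^n]^0$ is nonempty for every $n$. The inverse limit of these sets is therefore nonempty.
\end{proof}

\begin{remark}
We do not know whether the loss of $c$ levels in Theorem \ref{bt} is necessary when $e\geq p-1$, or whether $c$ can be made independent of the height.
\end{remark}

\end{document}
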